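\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tO}{\widetilde O}
\newcommand{\HS}{\mathrm{HS}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\im}{Im}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

\title{\bfseries Universality of local eigenvalue statistics for long\\ products of real and complex random matrices}
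\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study the eigenvalues of a product of $t$ independent $N\times N$ matrices with i.i.d.\ subgaussian entries, real or complex, when $t$ and $N$ grow together. For $N^{1-c}\le t\le N^{1+c}$ it is shown that the eigenvalues near any radius in the bulk can be coupled, one by one, with those of a product of Ginibre matrices, after a dilation determined by the fourth cumulant of the entries. No density, invariance or matching of higher moments is assumed. In the complex case it follows that the crossover from Ginibre statistics, through a theta-function process, to isolated log-normal rings is universal. In the real case the coupling takes real eigenvalues to real eigenvalues, and the expected fraction of real eigenvalues for $t$ proportional to $N$ is universal as well.
\end{abstract}

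\section{Introduction}
\label{sec:intro}

A product of independent random matrices is the simplest model for a linear evolution in a fluctuating environment, with applications from disordered conductors to chaotic dynamics~\cite{CPV:1993}. The growth rates of its singular values are the Lyapunov exponents, and those of its eigenvalues are the stability exponents~\cite{GSO:1987}. The statistics of the eigenvalues depend strongly on how the number of factors $t$ compares with the dimension $N$.

For fixed $N$ and large $t$ the eigenvalues separate. In a product of Ginibre matrices their moduli become independent and log-normal, as shown by Akemann, Burda and Kieburg~\cite{ABK:2014} for complex entries and by Ipsen~\cite{Ipsen:2015} for all three symmetry classes. For real entries all eigenvalues become real~\cite{Lak:2013,Forrester:2014}. More general factors are treated in~\cite{Guivarch:1990,Reddy:2019}. For fixed $t$ and large $N$ the eigenvalues instead form a two-dimensional Coulomb gas. Its bulk statistics are universal for a single matrix with i.i.d.\ entries~\cite{MO,Osman,DY}, and universality for a fixed number of factors was proved under moment matching in~\cite{KOV:2020}.

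The problem of local eigenvalue statistics in a double scaling limit was raised in~\cite{Ipsen:2015}, see also~\cite{ABK:2014}. It has since been studied for exactly solvable ensembles, where the transition takes place at $t\asymp N$. Jiang and Qi~\cite{JQ:2017} found the crossover of the spectral radius. Liu and Wang~\cite{LW} obtained the correlation functions of complex Ginibre products in all regimes, including a new critical kernel. Akemann and Byun~\cite{AB} computed the fraction of real eigenvalues of real Ginibre products at criticality. These results rest on determinantal or Pfaffian formulae.

Much less is known about long products with general entries. The available results concern the global distribution of singular values~\cite{IN:1992,HJ} and the growth of a single vector~\cite{HN:2020}. Universality of the local \emph{singular value} statistics of~\cite{ABK:2020,LWW:2023} was conjectured in~\cite{ABK:2020}, and it was proved at the edge for unitarily invariant factors in~\cite{Ahn:2023}. Eigenvalues pose a further difficulty. They depend on the relative position of the left and right singular vectors, while the condition number of the product is exponentially large.

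Three questions are therefore natural. (i) Is the critical eigenvalue process universal? (ii) Does the law of the entries leave any trace on the microscopic scale? (iii) How many eigenvalues of a product of real matrices, for instance sign matrices, are real? We answer the first two in the bulk and the third in expectation. To our knowledge these are the first results on local bulk eigenvalue statistics for general i.i.d.\ entries when $t$ and $N$ both diverge.

Section~\ref{sec:results} contains the main statements. The last factor of the product is analysed in section~\ref{sec:last} and the remaining factors in section~\ref{sec:remaining}. The two parts are combined in section~\ref{sec:eigenvalues}. Section~\ref{sec:conclusion} lists open problems, and three resolvent estimates are collected in an appendix.

\section{Background and main statements}
\label{sec:results}

Let $\F=\R$ ($\beta=1$) or $\F=\C$ ($\beta=2$). Let $\xi$ be a subgaussian random variable in $\F$ with $\E\xi=0$ and $\E\abs\xi^2=1$. For $\beta=2$ we also assume $\E\xi^2=0$. Its fourth cumulant is
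\[
\kappa=\E\abs\xi^4-1-2/\beta .
\]
Let $X,X_1,X_2,\dots$ be independent $N\times N$ matrices whose entries are independent copies of $\xi/\sqrt N$, and put
\[
Y=X_tX_{t-1}\cdots X_1 .
\]
A superscript $\circ$ marks the Ginibre case, in which $\xi$ is Gaussian and $\kappa=0$. The Lyapunov exponents in that case are, in decreasing order~\cite{Newman:1986,Ipsen:2015},
\[
\mu_k=\frac12\log\frac{2}{\beta N}+\frac12\psi\Big(\frac{\beta(N-k+1)}2\Big),\qquad k=1,\dots,N,
\]
where $\psi$ is the digamma function. To look at the spectrum near the $k$-th ring we set
\begin{equation}
\lambda=\exp\Big(-\frac{\kappa k}{2N^2}\Big),\qquad \rho=\lambda^te^{t\mu_k},\qquad \rho^\circ=e^{t\mu_k}.
\label{rho}
\end{equation}
We denote the eigenvalues of $Y/\rho$ by $z_1,\dots,z_N$ and those of $Y^\circ/\rho^\circ$ by $w_1,\dots,w_N$.

\begin{theorem}
\label{thm:main}
There is an absolute constant $c_0>0$ with the following property. Fix $0<c\le c_0$, $0<\delta<1/2$ and the law of $\xi$. Let $N$ be sufficiently large, and let
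\[
N^{1-c}\le t\le N^{1+c},\qquad \delta N\le k\le(1-\delta)N,\qquad \Lambda=N^{2c}.
\]
Then $Y$ and $Y^\circ$ can be coupled so that, with probability at least $1-N^{-10c}$, there is a labelling of the eigenvalues for which every $i$ satisfies one of the following:
\begin{enumerate}
\item[(a)] $\abs{z_i}>e^{\Lambda}$ and $\abs{w_i}>e^{\Lambda}$;
\item[(b)] $\abs{z_i}<e^{-\Lambda}$ and $\abs{w_i}<e^{-\Lambda}$;
\item[(c)] $\abs{z_i/w_i-1}\le N^{-10c}$ and, for $\beta=1$, $z_i$ is real if and only if $w_i$ is real.
\end{enumerate}
Moreover, (a) holds for $i\le k-N^{4c}$ and (b) holds for $i>k+N^{4c}$.
\end{theorem}

The annulus $e^{-\Lambda}\le\abs z\le e^\Lambda$ spans of order $\Lambda N/t\ge N^c$ rings, and the error in (c) is far below the distance between neighbouring eigenvalues. Local limit theorems for Ginibre products therefore carry over to $Y$. The law of $\xi$ enters only through the dilation $\lambda^t$. For $k\approx qN$ it moves the pattern inwards by $\kappa q(1-q)$ ring spacings, so it is visible in the critical regime.

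The Ginibre limits in the complex case are Theorems 1.1--1.3 of~\cite{LW}. Writing them in logarithmic coordinates and applying Theorem~\ref{thm:main} gives the following.

\begin{corollary}
\label{cor:complex}
Let $\beta=2$, $N^{1-c_0}\le t\le N^{1+c_0}$ and $k=\lfloor qN\rfloor+1$ with $0<q<1$. The following point processes converge in law as $N\to\infty$.
\begin{enumerate}
\item[(i)] If $t/N\to0$, the points $\sqrt{(N-k)/t}\,\log z_i$ converge to the Ginibre process of intensity $1/\pi$.
\item[(ii)] If $t/(N-k)\to b\in(0,\infty)$, the points $(\log\abs{z_i},\arg z_i)$ converge to the determinantal process on the cylinder with kernel
\[
K(x,\theta;x',\theta')=\frac1{\sqrt{2\pi^3b}}\sum_{j\in\mathbb Z}\exp\Big[-\frac{(x-jb/2)^2+(x'-jb/2)^2}{b}+ij(\theta-\theta')\Big].
\]
\item[(iii)] If $t/N\to\infty$, the points $(2\sqrt{(N-k)/t}\,\log\abs{z_i},\arg z_i)$ converge to a single point with independent coordinates, one standard normal and the other uniform.
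\end{enumerate}
\end{corollary}

For real matrices, let $\mathcal N(Y)$ be the number of real eigenvalues of $Y$.

\begin{corollary}
\label{cor:real}
Let $\beta=1$ and $t/N\to\gamma\in(0,\infty)$. Then $\E\mathcal N(Y)=\E\mathcal N(Y^\circ)+o(N)$. In particular, along even $N$ with $t=\gamma N$,
\[
\frac{\E\mathcal N(Y)}{N}\longrightarrow\int_0^1\erf\sqrt{\frac{\gamma}{8s}}\;ds .
\]
\end{corollary}

The value of the limit for Ginibre matrices is Theorem 1.1 of~\cite{AB}.

The proof reduces the problem to a window of $d$ indices around $k$. Throughout we put
\[
d=2\lfloor N^{4c}\rfloor,\qquad n=k+d/2,\qquad \alpha=n/N,
\]
and $P$ is the $n\times d$ matrix formed by the last $d$ coordinate vectors of $\F^n$. The singular values of $X_{t-1}\cdots X_1/\rho$ outside the window are either enormous or negligible. As a result the eigenvalues in the annulus are close to those of a $d\times d$ matrix $\Sigma_0S$. Here $\Sigma_0$ contains the singular values inside the window, and $S$ is a Schur complement of $X_t$ in the bases of singular vectors. The central step is Proposition~\ref{prop:last}: in \emph{arbitrary} bases this Schur complement is asymptotically a ratio of two Ginibre matrices. Thus a single factor restores isotropy, and no information about singular vectors is needed.

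\paragraph{Conventions.}
Constant factors $C,c'>0$ may depend on $c$, $\delta$ and $\xi$, but exponents denoted by $C$ are absolute. A quantity is \emph{small} if it is $O(N^{-a})$ for an absolute $a>0$, provided that $c_0$ is small enough. The exponent $a$ may change from line to line, but it never depends on $c$. Hence $d^C$ times a small quantity is small. We choose $c_0$ last. A quantity is \emph{tiny} if it is $O(N^{-D})$ for every $D$. An event holds \emph{typically} if its complement has small probability, and \emph{overwhelmingly} if its complement has tiny probability.

Two random variables are \emph{close} if they can be coupled so that their distance is typically small. By Strassen's theorem this means that their Prokhorov distance is small. The relation is transitive. All estimates are uniform in the deterministic matrices involved, so they may be applied conditionally.

We write $Z\prec\phi$ if $\abs Z\le N^\epsilon\phi$ overwhelmingly for every fixed $\epsilon>0$. For a matrix, $Z=O_\prec(\phi)$ means that $u^*Zv\prec\phi$ uniformly in deterministic unit vectors $u,v$. An ordinary $O(\cdot)$ refers to the operator norm. The letters $g,g_1,g_2,\dots$ denote matrices with independent standard Gaussian entries in $\F$, and $\Omega$ denotes a Haar unitary matrix (orthogonal for $\beta=1$). A random matrix is \emph{isotropic} if its law is invariant under multiplication by unitary matrices on either side. Such a matrix has the same law as its adjoint.

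\section{Derivation for the last factor}
\label{sec:last}

Split an $n\times n$ matrix $A$ into blocks labelled $+$ (the first $n-d$ indices) and $0$ (the last $d$ indices). Its Schur complement is
\[
S(A)=A_{00}-A_{0+}A_{++}^{-1}A_{+0}=(P^*A^{-1}P)^{-1}.
\]
We compare it with the $d\times d$ matrix
\begin{equation}
S=\sqrt\alpha\,g_1g_2^{-1}.
\label{spherical}
\end{equation}
This matrix is isotropic, so $g_1g_2^{-1}$ and $g_2^{-1}g_1$ have the same law. For every absolute $a>0$ we have $\norm{S^{\pm1}}\le N^a$ typically.

\begin{proposition}
\label{prop:last}
Let $U,V$ be any deterministic $N\times n$ isometries over $\F$, and let $A=V^*XU$. Then $A$ can be coupled with $S$ so that, typically, $S(A)=S(I+E)$ with $\norm E$ small, and the norms of $A^{-1}$, $A_{++}^{-1}$ and $S(A)^{\pm1}$ are at most $N^C$.
\end{proposition}

It suffices to show that $\norm{A^{-1}}\le N^2$ typically and that $P^*A^{-1}P$ is close to $S^{-1}$. The remaining bound then follows from $A_{++}^{-1}=(A^{-1})_{++}-(A^{-1})_{+0}S(A)(A^{-1})_{0+}$.

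We add a weak Gaussian component and later remove it by comparison of resolvents, as in~\cite{EYY:2012}. The point of the Gaussian component is that, in a suitable random basis, many rows of $A$ become purely Gaussian. For any matrix $A$ and $\eta>0$ we use
\[
G(A;\eta)=\begin{pmatrix}-i\eta&A\\A^*&-i\eta\end{pmatrix}^{-1}
=\begin{pmatrix}i\eta(AA^*+\eta^2)^{-1}&A(A^*A+\eta^2)^{-1}\\A^*(AA^*+\eta^2)^{-1}&i\eta(A^*A+\eta^2)^{-1}\end{pmatrix},
\qquad h_s(A;\eta)=\frac{\tr G_{ss}}{iN}.
\]
The spectral theorem gives the Ward identity $\abs{Gv}^2=\im(v^*Gv)/\eta$. It also gives, for $y\ge1$,
\begin{equation}
G(A;\eta)=O_\prec(\phi)\quad\Longrightarrow\quad G(A;\eta/y)=O_\prec(y\phi).
\label{monotone}
\end{equation}

\paragraph{Step 1: the Gaussian component.}
Let $\tau=N^{-1/1000}$ and $m=\lceil\tau^{-60}\rceil$. We may assume $d\le1/\tau$. Obtain $X'$ by multiplying the entries of $X$ by independent variables equal to $p^{-1/2}$ with probability $p=(1-\tau)^3$, and to zero otherwise. The entries of
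\[
X^\tau=\sqrt{1-\tau}\,X'+\sqrt\tau\,X^\circ
\]
have the same moments up to order three as those of $X$. The fourth moments differ by $O(\tau N^{-2})$.

We first treat $A^\tau=V^*X^\tau U$, conditionally on $A_0=\sqrt{1-\tau}\,V^*X'U$. Let the columns of $L_0$ be left singular vectors of $A_0$ for its $m$ smallest singular values, and let $L$ contain the other left singular vectors. Put $A_1=L^*A_0$ and $Q=L^*P$. We claim that, overwhelmingly, $\norm{A_0}\le C$,
\begin{equation}
\norm{L_0^*A_0}\le Cm^2/N,\qquad \norm{L_0^*P}^2\le m^3/N,
\label{low}
\end{equation}
and, for all $N^{-1/2}\le\omega\le5$,
\begin{equation}
(Q\oplus P)^*G(A_1;\omega)(Q\oplus P)=i\nu(\omega)I+O(\tau),\qquad h_1(A_1;\omega)=\alpha\nu(\omega)+O(\tau),
\label{initial}
\end{equation}
where $\nu(\omega)=2/(\omega+\sqrt{\omega^2+4\alpha})$.

Indeed, Lemma~\ref{lem:local} gives $h_1(A_0;\eta)\ge c'$ at $\eta=m^2/N$. The singular values above $y\eta$ contribute at most $(2/y)h_1(A_0;y\eta)\le C/y$ to this quantity. For a large constant $y$ there are therefore at least $c'N\eta/2\ge m$ singular values below $y\eta$. The bound on $P^*G_{11}(A_0;y\eta)P$ gives the second part of~\eqref{low}, and the same bound holds for the right singular vectors. Lemma~\ref{lem:local} also gives~\eqref{initial} with $A_0,P$ in place of $A_1,Q$. Deleting the $m$ singular values changes the left-hand sides by $O(m^3/N\omega)=O(\tau)$. This proves the claim, and we now fix such an $A_0$.

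The rows of $A^\tau$ split into two independent groups,
\[
A_2=L^*A^\tau=A_1+\sqrt{\tau/N}\,g',\qquad L_0^*A^\tau=L_0^*A_0+\sqrt{\tau/N}\,g .
\]
By~\eqref{low}, deleting the mean $L_0^*A_0$ changes the law of $A^\tau$ by at most $C\sqrt{N/\tau}\,m^{5/2}/N\le\tau$ in total variation. We delete it, and call the resulting matrix $\widetilde A$.

\paragraph{Step 2: the rectangular part.}
The matrix $A_2$ has size $(n-m)\times n$. Let $A_2^+$ be its pseudo-inverse, and let the columns of $K$ be an orthonormal basis of its kernel. We show that, overwhelmingly,
\begin{equation}
\begin{aligned}
\Gamma_1&:=P^*KK^*P=\frac mn\big(I+O(\tau)\big),&\qquad P^*A_2^+Q&=O(\sqrt\tau),\\
\Gamma_2&:=Q^*(A_2A_2^*)^{-1}Q=\frac Nm\big(I+O(\tau)\big),&\qquad \norm{A_2^+}_\HS^2&\le CN^2/m .
\end{aligned}
\label{rectangular}
\end{equation}

First we bound $\norm{A_2^+}$ by means of a random test vector, as in~\cite{BC:2010}. For a unit vector $v$, the number $\abs{A_2^+v}^{-1}$ is the distance of the row $v^*A_2$ from the span of the rows $u^*A_2$ with $u\perp v$. Its square stochastically dominates $(\tau/\beta N)\chi^2_{\beta(m+1)}$. With $r=\lfloor m/4\rfloor$ this gives $\E\abs{A_2^+v}^{2r}\le(CN/\tau m)^r$. On the other hand, the average of $\abs{A_2^+v}^{2r}$ over the unit sphere is at least $\norm{A_2^+}^{2r}(m/CN)^r$. By Markov's inequality, overwhelmingly,
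\begin{equation}
\norm{A_2^+}^2\le CN^2/(\tau m^2).
\label{gap}
\end{equation}

Next let $\tau m/N\le\eta\le1$. Write $G=G(A_2;\eta)$, $h_s=h_s(A_2;\eta)$ and
\[
\omega_1=\eta+\tau h_2,\qquad\omega_2=\eta+\tau h_1,\qquad\omega=\sqrt{\omega_1\omega_2},\qquad b=h_2-h_1=\frac m{N\eta}.
\]
Thus $\omega_2\le\omega_1\le\omega_2+1$. We compare $G$ with
\begin{equation}
M=\begin{pmatrix}-i\omega_1&A_1\\A_1^*&-i\omega_2\end{pmatrix}^{-1}
=\begin{pmatrix}\sqrt{\omega_2/\omega_1}\,G_{11}(A_1;\omega)&G_{12}(A_1;\omega)\\G_{21}(A_1;\omega)&\sqrt{\omega_1/\omega_2}\,G_{22}(A_1;\omega)\end{pmatrix},
\label{M}
\end{equation}
which has norm at most $1/\omega_2$. We claim that $G=O_\prec(\tau^{-2})$ and that $\omega_2\ge c'\tau^2$ overwhelmingly. This is trivial for $\eta=1$. We decrease $\eta$ in a bounded number of steps, each by a factor of at most $1/\tau$.

After such a step, \eqref{monotone} and the monotonicity of $h_1/\eta$ give $G=O_\prec(\tau^{-3})$ and $\omega_2\ge c'\tau^3$. Lemma~\ref{lem:gauss} yields $M^{-1}G=I+O_\prec(\tau^{17})$. The matrix $M$ is random only through $(\omega_1,\omega_2)$, so a union bound over a net of polynomial size for this pair gives
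\begin{equation}
G=M+O_\prec(\tau^{14}),\qquad h_1=\sqrt{\omega_2/\omega_1}\;h_1(A_1;\omega)+O(\tau^{13}).
\label{selfconsistent}
\end{equation}
By~\eqref{initial} and the trivial bound $1/\omega$, we have $h_1(A_1;\omega)\le C$. Hence $h_1\le C$ and $\omega_1\le3$. It follows that $h_1(A_1;\omega)\ge c'$, so $\omega_2\ge\tau h_1\ge c'\tau\sqrt{\omega_2}$. This restores $\omega_2\ge c'\tau^2$, and then~\eqref{selfconsistent} restores $G=O_\prec(\tau^{-2})$. The claim follows, and so does~\eqref{selfconsistent} in the whole range.

Now take $\eta=\tau m/N$ or $\eta=2\tau m/N$. Up to factors $1+O(\tau)$ we have $h_2=b$, $\omega_1=\tau h_2$ and $\omega_2=\tau h_1$, and~\eqref{selfconsistent} becomes $h_1h_2=h_1(A_1;\omega)^2$. Thus $\omega=O(\tau)$. Since $\nu(0)=\alpha^{-1/2}$, we obtain $h_1=\alpha/b$ and $\sqrt{\omega_1/\omega_2}=b/\sqrt\alpha$, with the same precision. Equations~\eqref{initial}, \eqref{M} and~\eqref{selfconsistent} give
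\[
\eta^2P^*(A_2^*A_2+\eta^2)^{-1}P=\frac mn\big(I+O(\tau)\big),\quad
Q^*(A_2A_2^*+\eta^2)^{-1}Q=\frac Nm\big(I+O(\tau)\big),\quad
P^*G_{21}Q=O(\tau).
\]
By~\eqref{gap}, $\eta^2\norm{A_2^+}^2=O(\tau)$. This gives the estimate for $\Gamma_2$, and also $\norm{A_2^+}_\HS^2\le2Nh_1/\eta\le CN^2/m$.

For $\Gamma_1$, let $R_\eta=\eta^2P^*(A_2^*A_2+\eta^2)^{-1}P-\Gamma_1\ge0$ be the contribution of the non-zero singular values. At $\eta=\tau m/N$ we have $R_{2\eta}\ge3R_\eta$ by~\eqref{gap}, whereas $R_{2\eta}-R_\eta=O(\tau m/N)$. Hence $R_\eta=O(\tau m/N)$. Finally, the singular value decomposition and the Cauchy--Schwarz inequality give $\norm{P^*(A_2^+-G_{21})Q}^2\le\norm{R_\eta}\norm{\Gamma_2}=O(\tau)$. This proves~\eqref{rectangular}.

\paragraph{Step 3: the Gaussian rows.}
Given $A_2$, the $m\times m$ matrix $g_0=gK$ is standard Gaussian and independent of $gA_2^+$. Direct multiplication verifies that
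\begin{equation}
\widetilde A^{-1}=A_2^+L^*-Kg_0^{-1}gA_2^+L^*+\sqrt{N/\tau}\,Kg_0^{-1}L_0^* .
\label{inverse}
\end{equation}
Let $x=N^a\le1/\tau$, where the absolute constant $a>0$ will be fixed in Step 4. For a fixed vector $v$, the ratio $\abs v/\abs{g_0^{-1}v}$ is distributed as the modulus of a scalar Gaussian. For a standard Gaussian vector $v$ and fixed $g_0$, we have $\abs{g_0^{-1}v}^2\ge\norm{g_0^{-1}}_\HS^2/2$ with probability at least $c'$. Therefore $\Prob(\norm{g_0^{-1}}_\HS^2>xm)\le Cx^{-1/2}$. Given $A_2$ and $g_0$, the squared Hilbert--Schmidt norm of the second term in~\eqref{inverse} has mean $\norm{g_0^{-1}}_\HS^2\norm{A_2^+}_\HS^2$. By~\eqref{rectangular} and Markov's inequality, typically
\begin{equation}
\norm{\widetilde A^{-1}}_\HS\le xN .
\label{HS}
\end{equation}

In $P^*\widetilde A^{-1}P$ the first and third terms of~\eqref{inverse} are typically small, by~\eqref{low} and~\eqref{rectangular}. For the second term write $P^*K=\Gamma_1^{1/2}J^*$ and $gA_2^+Q=g''\Gamma_2^{1/2}$. Here $J$ is an $m\times d$ isometry, and $g''$ is standard Gaussian and independent of $g_0$. Let the columns of $J'$ be an orthonormal basis of the orthogonal complement of $g_0(\ker J^*)$. We have $J^*g_0^{-1}=(J'^*g_0J)^{-1}J'^*$, which is the projection identity used by Tao and Vu~\cite{TV:2010}. So the second term equals
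\[
-\Gamma_1^{1/2}(J'^*g_0J)^{-1}(J'^*g'')\,\Gamma_2^{1/2}.
\]
The two matrices in parentheses are independent standard Gaussian matrices of size $d$. By~\eqref{rectangular}, $P^*\widetilde A^{-1}P$ is close to $S^{-1}$. This conclusion and~\eqref{HS} also hold for $A^\tau$, by Step 1.

\paragraph{Step 4: removal of the Gaussian component.}
Let $\eta_1=1/(Nx^2)$ and $\eta_2=1/(Nx^4)$, and consider
\[
Z=P^*G_{21}(A;\eta_2)P,\qquad \zeta=\eta_1^2\tr(A^*A+\eta_1^2)^{-1}=\tfrac12\eta_1\im\tr G(A;\eta_1).
\]
Replace the entries of $X$ by those of $X^\tau$ one at a time. By Lemma~\ref{lem:local}, both resolvents are $O_\prec(x^4)$ for every intermediate matrix. By resolvent expansion this persists when one entry is changed by $O_\prec(N^{-1/2})$.

The derivatives of $Z$ and $\zeta$ with respect to one entry are sums of products of matrix elements of $G$ and of $\eta_1G(A;\eta_1)^2$ between deterministic vectors of norm at most one. The Ward identity bounds the elements of the second kind by those of the first. So the derivatives up to order five are overwhelmingly at most $(dx)^C$, and they are always at most $N^C$.

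Let $f$ be a smooth function that equals one on a given set and vanishes outside its $x^{-1}$-neighbourhood, with derivatives up to order five bounded by $(dx)^C$. By Taylor expansion and the moment comparison of Step 1, the $N^2$ replacements change $\E f(Z,\zeta)$ by at most $(dx)^C(\tau+N^{-1/2})$. We fix $a$ so that this is small. Then the pairs $(Z,\zeta)$ for $A$ and for $A^\tau$ are close.

For $A^\tau$ we have $\zeta\le x^{-2}$ typically, by~\eqref{HS}. Hence $\zeta<1/2$ typically for both matrices, and so all their singular values $\sigma$ exceed $\eta_1$. In that case
\[
0\le\frac1\sigma-\frac{\sigma}{\sigma^2+\eta_2^2}\le\frac{2\eta_2^2}{\eta_1^2}\cdot\frac{\eta_1}{\sigma^2+\eta_1^2}.
\]
Since $G(A;\eta_1)=O_\prec(x^2)$, the Cauchy--Schwarz inequality shows that the entries of $P^*A^{-1}P-Z$ are $O_\prec(x^{-2})$ on this event. The same holds for $A^\tau$. Thus $P^*A^{-1}P$ is close to $S^{-1}$, and Proposition~\ref{prop:last} is proved.\qed

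\section{Derivation for the remaining factors}
\label{sec:remaining}

We follow an orthonormal frame through the product, as in Newman's calculation of the Lyapunov exponents~\cite{Newman:1986}, but we retain a whole diagonal block of each triangular factor. Let $X_0$ be an independent Ginibre matrix, and let $V_0$ consist of the first $n$ coordinate vectors of $\F^N$. Define the QR decompositions
\[
X_jV_j=V_{j+1}R_j,\qquad j=0,\dots,t-1,
\]
with non-negative diagonals. Let $B_j=P^*R_jP$ and $B=B_{t-1}\cdots B_0$. Then $B$ is the lower right $d\times d$ block of the triangular factor of $X_{t-1}\cdots X_0V_0$. In the Ginibre case the $B_j^\circ$ are i.i.d., and $B_j^{\circ*}B_j^\circ$ is a Wishart matrix.

\begin{proposition}
\label{prop:window}
The vectors of ordered logarithms of the singular values of $B$ and of $\lambda^tB^\circ$ are close.
\end{proposition}

Since there are about $N$ factors, each must be compared with precision better than $1/N$. For an $N\times n$ isometry $V$ put
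\begin{equation}
T=V(V^*X^*XV+N^{-10})^{-1}V^*,\qquad D(X)=P^*V^*TVP .
\label{T}
\end{equation}
Call $V$ \emph{flat} if, for all $j$ and all columns $v$ of $VP$,
\[
\abs{(VV^*)_{jj}-\alpha}\le d^2N^{-1/2},\qquad \abs{v_j}\le d^2N^{-1/2},\qquad \abs[\big]{\textstyle\sum_jv_j}\le d^2 .
\]
Take $X=X_j$ and $V=V_j$. By Lemma~\ref{lem:tall} and triangularity we have overwhelmingly, up to errors $O(N^{-10})$,
\[
D(X_j)=(B_j^*B_j)^{-1},\qquad V_{j+1}V_{j+1}^*=X_jTX_j^*,\qquad V_{j+1}P=X_jTV_jPB_j^* .
\]
The same lemma then shows that $V_{j+1}$ is overwhelmingly flat, whatever $V_j$ is.

\begin{lemma}
\label{lem:step}
Let $V$ be deterministic and flat. If a function $\Phi$ and its derivatives up to order five are bounded by one, then
\[
\E\Phi(D(X))=\E\Phi(\lambda^{-2}D(X^\circ))+O(d^CN^{-3/2}).
\]
\end{lemma}

\begin{proof}
We use the interpolation of~\cite{KY:2017}: the entries of $X^\theta$ are independent, with the law of $\xi/\sqrt N$ with probability $\theta$ and Gaussian otherwise. For $X=X^\theta$ put
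\[
\cT=\begin{pmatrix}XTX^*-I&XT\\TX^*&T\end{pmatrix}.
\]
The index $i$ refers to a coordinate vector of the first block, $j$ to one of the second block, and $a,b$ to columns of $VP$ in the second block. Thus $D_{ab}=\cT_{ab}$. Adding $y$ to $X_{ij}$ replaces $\cT$ by $\sum_{r\ge0}(-1)^r\cT(\Delta\cT)^r$, where $\Delta=ye_ie_j^*+\bar ye_je_i^*$.

Let $\tO$ denote a bound that holds overwhelmingly up to a factor $d^C$. Lemma~\ref{lem:tall} and flatness give $\norm\cT\le C$ and
\begin{gather}
\cT_{ii}=\alpha-1+\tO(N^{-1/2}),\qquad \cT_{jj}=\frac\alpha{1-\alpha}+\tO(N^{-1/2}),\qquad \cT_{ai},\,\cT_{aj},\,\cT_{ij}=\tO(N^{-1/2}),\label{entries}\\
\textstyle\sum_i\cT_{ai},\quad\sum_j\cT_{aj},\quad\sum_i\cT_{ij},\quad\sum_j\cT_{ij}\;=\;\tO(1).\label{sums}
\end{gather}
By~\eqref{entries}, the bounds~\eqref{sums} remain true if a sum over $i$ is weighted by $\cT_{ii}$, or a sum over $j$ by $\cT_{jj}$. The bounds~\eqref{entries} persist when one entry is changed by $O_\prec(N^{-1/2})$. Every derivative of $D$ in an entry has two off-diagonal end factors, so it is $\tO(1/N)$. It is also always at most $N^C$.

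Let $f=\Phi\circ D$. The derivative of $\E f(X^\theta)$ in $\theta$ is a sum over $(i,j)$ of the difference between resampling the entry $(i,j)$ from the two laws. Expand each term about $X^\theta$ in powers of $y-X^\theta_{ij}$, where $y$ is the new value. The first two moments agree, so
\begin{equation}
\frac{d}{d\theta}\E f(X^\theta)=\sum_{i,j}\E\,(\E_y-\E^\circ_y)\big[f^{(3)}_{ij}(y)+f^{(4)}_{ij}(y)\big]+O(d^CN^{-3/2}).
\label{interpolation}
\end{equation}
Here $f_{ij}^{(r)}(y)$ is the term of degree $r$ in the Taylor series of $f(X^\theta+ye_ie_j^*)$, and $\E_y,\E_y^\circ$ average over the two laws. The error consists of the fifth-order remainder, of size $d^CN^2N^{-5/2}N^{-1}$, and of the fourth-order term that is linear in $X^\theta_{ij}$. The latter has mean zero if its coefficient is evaluated at $X^\theta_{ij}=0$, so it has the same size.

Terms in~\eqref{interpolation} in which $\Phi$ is differentiated more than once contain two derivatives of $D$, and contribute $\tO(N^{-3/2})$. In the other terms the factor $\Phi'(D)$ does not depend on $(i,j)$.

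At third order the moment is $O(N^{-3/2})$ and independent of $(i,j)$. It multiplies products $\cT_{a\cdot}\cT_{\cdot\cdot}\cT_{\cdot\cdot}\cT_{\cdot b}$ in which $i$ and $j$ each occur three times. We claim that the sum of such a product over $i,j$ is $\tO(1)$. If there is no diagonal factor, this follows from~\eqref{entries}. If there is one, say $\cT_{ii}$, then $i$ occurs in exactly one other factor. The sum over $i$ of these two factors is $\tO(1)$, and the other two factors give $\tO(1/N)$. If there are two, they are $\cT_{ii}$ and $\cT_{jj}$, and the double sum factorizes into two weighted sums~\eqref{sums}. So the third order contributes $\tO(N^{-3/2})$.

At fourth order, products with an off-diagonal middle factor contribute $\tO(N^{-3/2})$. The others carry $\abs y^4$ and sum to
\[
\frac\kappa{N^2}\sum_{i,j}\big(\cT_{aj}\cT_{ii}^2\cT_{jj}\cT_{jb}+\cT_{ai}\cT_{jj}^2\cT_{ii}\cT_{ib}\big)
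=\frac\kappa N\Big(\alpha(1-\alpha)(T^2)_{ab}-\frac{\alpha^2}{1-\alpha}T_{ab}\Big)+\tO(N^{-3/2}).
\]
Here we used $TX^*XT=T+O(N^{-10})$. By Lemma~\ref{lem:tall} the right-hand side is $(\kappa\alpha/N)(D_*)_{ab}+\tO(N^{-3/2})$, where $D_*=(1-\alpha)^{-1}I$. Also $D=D_*+\tO(N^{-1/2})$. Integration over $\theta$ gives
\[
\E\Phi(D(X))-\E\Phi(D(X^\circ))=\frac{\kappa\alpha}N\,\Phi'(D_*)[D_*]+O(d^CN^{-3/2}).
\]
Since $\lambda^{-2}=1+\kappa\alpha/N+O(d/N^2)$, this is the assertion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:window}]
Let $H=\Omega(I+\epsilon g)$ and $\widehat B_j=\lambda\Omega_jB_j^\circ$ be independent $d\times d$ matrices, where $\epsilon=N^{-a}$. All of them are isotropic. Taking adjoints shows that independent isotropic matrices commute in law, which is the weak commutation relation of~\cite{IK:2014}.

Let $F$ be a measurable function of the singular values, with values in $[0,1]$, and define
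\[
F_j(Z)=\E F(H\widehat B_{t-1}\cdots\widehat B_{j+1}Z)=\E F(\widehat B_{t-1}\cdots\widehat B_{j+1}HZ).
\]
This function is invariant under $Z\mapsto UZ$ for unitary $U$, and $F_{j-1}(Z)=\E F_j(\lambda B_j^\circ Z)$. With $Z_j=B_{j-1}\cdots B_0$ and the $B_j^\circ$ independent of the $B_j$, we obtain
\begin{equation}
\E F(HB)-\E F(H\lambda^tB^\circ)=\sum_{j=0}^{t-1}\E\big[F_j(B_jZ_j)-F_j(\lambda B_j^\circ Z_j)\big].
\label{telescope}
\end{equation}
Condition on $X_0,\dots,X_{j-1}$ and put $\Phi(D)=F_j(D^{-1/2}Z_j)$. This is the integral of a fixed function, bounded by one, against the Gaussian density of $(I+\epsilon g)D^{-1/2}$. Differentiating the density shows that the derivatives of $\Phi$ up to order five are at most $(d/\epsilon)^C$ in a fixed neighbourhood of $D_*$. Cutting $\Phi$ off outside this neighbourhood causes a tiny error.

For $j\ge1$ the frame $V_j$ is overwhelmingly flat. So Lemma~\ref{lem:step} bounds the $j$-th term of~\eqref{telescope} by $(d/\epsilon)^CN^{-3/2}$. The term $j=0$ is at most $(d/\epsilon)^C/N$, because $X_0$ is Gaussian and $\lambda=1+O(1/N)$. For a suitable absolute $a$ the sum is small, uniformly in $F$. Hence the singular values of $HB$ and $H\lambda^tB^\circ$ are at small total variation distance. Multiplication by $H$ overwhelmingly changes each singular value by a factor $1+O(\epsilon d)$, and the proposition follows.
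\end{proof}

\section{Derivation for the eigenvalues}
\label{sec:eigenvalues}

Let $\cA_r=\{z:e^{-r\Lambda}\le\abs z\le e^{r\Lambda}\}$. On the Riemann sphere we use the path pseudo-metric with length element $\abs{dz}/\abs z$ in $\cA_2$ and zero outside. A non-zero polynomial of degree at most $N$ is regarded as having $N$ zeros, the missing ones being at infinity. The distance between two such collections is the maximal displacement, minimized over all matchings.

\begin{lemma}
\label{lem:stability}
Let $A=\Sigma_0S$, where $S$ is given by~\eqref{spherical} and $\Sigma_0\ge0$ is diagonal and independent of $S$. Let $\epsilon=N^{-a}$ with $a>0$ absolute. The following statements hold typically.
\begin{enumerate}
\item[(i)] Suppose that a polynomial $p$ of degree at most $N$ satisfies
\begin{equation}
p(z)=z^{N-n}e^{f(z)}\det\big[A(I+E_1(z))-z(I+E_2(z))\big],\qquad z\in\cA_3,
\label{pencil}
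\end{equation}
with $f,E_1,E_2$ holomorphic and $\norm{E_1},\norm{E_2}\le\epsilon$. Then its zeros are at small distance from those of $z^{N-n}\det(A-z)$.
\item[(ii)] For $\beta=1$, no real point $x\in\cA_2$ has two eigenvalues $z$ of $A$, counted with multiplicity, with $\abs{z/x-1}\le\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition on $\Sigma_0$. Put $\Delta_z=(\alpha\Sigma_0^2+\abs z^2)^{1/2}$ and $\mathcal P(z)=\Delta_z^{-1}(\sqrt\alpha\,\Sigma_0g_1-zg_2)$. Then
\begin{equation}
z(A-z)^{-1}=g_2\,\mathcal P(z)^{-1}\,z\Delta_z^{-1},\qquad\norm{z\Delta_z^{-1}}\le1 .
\label{normalized}
\end{equation}
The rows of $\mathcal P(z)$ are independent. Each is a combination of two independent standard Gaussian vectors, with coefficients whose squared moduli sum to one. Its distance from the span of the other rows is therefore at most $y$ with probability $O(y)$. Hence $\Prob(\norm{\mathcal P(z)^{-1}}>y)\le Cd^{3/2}/y$, and $u(z)=\norm{z(A-z)^{-1}}^{1/2}$ has mean at most $Cd$. Typically, then, $\int_{\cA_4}u(z)\abs z^{-2}d^2z\le\epsilon^{-1/8}$.

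In the coordinate $\log z$, draw a disc of radius $r=\epsilon^{1/8}$ around each non-zero eigenvalue of $A$. The function $u$ is subharmonic away from the eigenvalues, so $u\le\epsilon^{-3/8}$ in $\cA_3$ outside the discs. At such points $\norm{(A-z)^{-1}(AE_1-zE_2)}\le3\epsilon^{1/4}$. The determinant in~\eqref{pencil} divided by $\det(A-z)$ is then within $1/2$ of one.

Choose one circle around the origin in each component of $\cA_3\setminus\cA_2$, avoiding the discs. By the argument principle the two polynomials have equally many zeros inside either circle. Between the circles all their zeros lie in the discs, and they have equally many in each connected component of the union of the discs. These components have diameter at most $2dr$. This proves (i).

For (ii), note that $\mathcal P(x)$ is a real standard Gaussian matrix when $x$ is real. Its two smallest singular values satisfy $\Prob(s_d\le y)\le d^Cy$ and $\Prob(s_{d-1}\le y)\le d^Cy^4$, by~\cite{Szarek:1991}. Overwhelmingly $\norm{g_2}\le d$. If two eigenvalues satisfy $\abs{z/x-1}\le3\epsilon$, then Weyl's product inequality applied to~\eqref{normalized} gives $s_ds_{d-1}\le9d^2\epsilon^2$. This forces $s_{d-1}\le\epsilon^{1/2}$ or $s_d\le9d^2\epsilon^{3/2}$, which has probability at most $d^C\epsilon^{3/2}$. A union bound over a logarithmic grid of $O(\Lambda/\epsilon)$ real points finishes the proof.
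\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $X_{t-1}\cdots X_1/\rho=U\Sigma V^*$, with singular values in decreasing order, and put
\[
W=V^*X_tU,\qquad W'=V^*X_0 .
\]
The matrices $Y/\rho$ and $\Sigma W$ have the same eigenvalues. Split the indices into three blocks $+$, $0$ and $-$, of sizes $n-d$, $d$ and $N-n$. Conditionally on $X_1,\dots,X_{t-1}$, Proposition~\ref{prop:last} applies to the leading $n\times n$ blocks of $W$ and of $W'$. We denote their Schur complements by $S(W)$ and $S(W')$. Also $\norm W,\norm{W'}\le C$ overwhelmingly.

\emph{Separation of scales.} Let $\bar B=B/\rho$. By the definition of the QR decomposition,
\begin{equation}
\abs{\bar Bx}=\min_y\abs{\Sigma W'(y,x,0)},\qquad x\in\F^d .
\label{variational}
\end{equation}
Choosing $y$ so that the $+$ component vanishes gives $\norm{\bar B}\le N^C\norm{\Sigma_0}$ typically. Keeping only the first $n$ components gives $s_{\min}(\bar B)\ge N^{-C}s_{\min}(\Sigma_0)$.

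In the Ginibre case, the diagonal entry of $B^\circ$ with index $l\in\{n-d+1,\dots,n\}$ is a product of $t$ independent variables $\chi_{\beta(N-l+1)}/\sqrt{\beta N}$. Hence $\E(B^\circ_{ll}e^{-t\mu_l})^{\pm1}\le e^{Ct/N}$. At the two ends of the window, $t(\mu_l-\mu_k)$ has opposite signs and modulus at least $c'td/N\ge c'N^{3c}$. So the triangular matrix $B^\circ/\rho^\circ$ overwhelmingly has one singular value above $e^{7\Lambda}$ and one below $e^{-7\Lambda}$. By Proposition~\ref{prop:window} and the two preceding bounds, typically
\begin{equation}
\Sigma_+\ge e^{5\Lambda},\qquad\Sigma_-\le e^{-5\Lambda}.
\label{separation}
\end{equation}
Note that $e^{-\Lambda}$ is tiny.

\emph{Reduction to the window.} Let $z\in\cA_3$. Divide the $+$ rows of $\Sigma W-z$ by $\Sigma_+$ and the $-$ rows by $-z$. By~\eqref{separation} these rows become $(W_{++},W_{+0},W_{+-})$ and $(0,0,I)$, up to tiny holomorphic errors. Since $\norm{W_{++}^{-1}}\le N^C$, elimination of the two outer blocks gives
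\[
\det(\Sigma W-z)=z^{N-n}e^{f(z)}\det\big[\Sigma_0(S(W)+E(z))-z\big],
\]
where $E$ is tiny and holomorphic, and $f$ is holomorphic. By Proposition~\ref{prop:last} this has the form~\eqref{pencil} with $A=\Sigma_0S$. By Lemma~\ref{lem:stability}, the spectrum of $Y/\rho$ is close to the zeros of $z^{N-n}\det(A-z)$. The same holds for $Y^\circ/\rho^\circ$ and the corresponding matrix $A^\circ$.

\emph{Singular values of $A$.} For a matrix $Z$, a unit vector $v$ and $r>0$,
\begin{equation}
v^*Z^*Z(Z^*Z+r^2)^{-1}v=\min_x\big(\abs{v-x}^2+r^{-2}\abs{Zx}^2\big).
\label{envelope}
\end{equation}
Take $Z=\bar B$ and $e^{-4\Lambda}\le r\le e^{4\Lambda}$, and insert~\eqref{variational}. Change variables to $w=W'_{++}y+W'_{+0}x$ and $\tilde x=x+J_1w$, where $J_1=S(W')^{-1}W'_{0+}(W'_{++})^{-1}$. The minimum becomes
\[
\min_{\tilde x,w}\Big[\abs{v-\tilde x+J_1w}^2+r^{-2}\big(\abs{\Sigma_+w}^2+\abs{\Sigma_0S(W')\tilde x}^2+\abs{\Sigma_-(J_2\tilde x+J_3w)}^2\big)\Big],
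\]
where typically $\norm{J_s}\le N^C$ for $s=1,2,3$. This minimum is at most one, so the minimizing $w$ is tiny by~\eqref{separation}. Up to a tiny error it is therefore at least the value of~\eqref{envelope} for $Z=\Sigma_0S(W')$. For the opposite inequality take $w=0$, and let $\tilde x$ be the minimizer for that $Z$, which has norm at most one.

It follows that the ordered values of $\sigma^2/(\sigma^2+r^2)$, over the singular values $\sigma$, agree for $\bar B$ and $\Sigma_0S(W')$ up to a tiny error, simultaneously for all these $r$. So their log singular values agree up to a tiny error after truncation to $[-4\Lambda,4\Lambda]$. By Proposition~\ref{prop:last} we may replace $\Sigma_0S(W')$ by $A$ at the cost of a small error. Now apply Proposition~\ref{prop:window}, and then the same argument in the Ginibre case. We conclude that the singular values $s_l$ of $A$ and $s_l^\circ$ of $A^\circ$ can be coupled so that, typically, each $l$ satisfies one of
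\begin{equation}
\abs{s_l/s_l^\circ-1}\ \text{is small},\qquad s_l,s_l^\circ\ge e^{4\Lambda-1},\qquad s_l,s_l^\circ\le e^{-4\Lambda+1}.
\label{cases}
\end{equation}

\emph{Eigenvalues of $A$.} The laws of $A$ and $A^\circ$ are invariant under right multiplication by unitary matrices. Up to unitary similarity we may therefore realize them as $\diag(s)\Omega$ and $\diag(s^\circ)\Omega$, with the same independent $\Omega$. Let $\Omega_l$ and $e_l$ be the $l$-th rows of $\Omega$ and $I$. In the first two cases of~\eqref{cases}, multiply row $l$ of $\diag(s^\circ)\Omega-z$ by $s_l/s_l^\circ$. In the three cases, row $l$ then reads
\[
s_l\Omega_l-z\frac{s_l}{s_l^\circ}e_l,\qquad
s_l\Big(\Omega_l+\Big(\frac z{s_l}-\frac z{s_l^\circ}\Big)e_l\Big)-ze_l,\qquad
s_l\Omega_l-z\Big(e_l+\frac{s_l-s_l^\circ}z\Omega_l\Big).
\]
Thus $z^{N-n}\det(A^\circ-z)$ has the form~\eqref{pencil}. By Lemma~\ref{lem:stability} its zeros are close to those of $z^{N-n}\det(A-z)$.

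We glue the couplings together. Typically both $(z_i)$ and $(w_i)$ are then at small distance from the collection formed by $n-d$ points at infinity, the $d$ eigenvalues of $A$, and $N-n$ points at zero. Label them in this order. This gives all assertions of the theorem, with small errors, except the one about real eigenvalues.

Suppose that $\beta=1$, that neither (a) nor (b) holds for $i$, and that exactly one of $z_i,w_i$ is real. The other one and its complex conjugate are two eigenvalues at small distance from that real point. Then $A$ also has two such eigenvalues, which Lemma~\ref{lem:stability}(ii) typically excludes.

Only finitely many small quantities have occurred. So we can choose $c_0$ such that all of them are $o(N^{-10c})$ for $c\le c_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:real}]
Fix $\delta$ and take $c=c_0$. The points $t\mu_k$ with $\delta N\le k\le(1-\delta)N$ have spacings of order one. Fill their range with as many intervals $I$ of length $\Lambda$ as possible, separated by gaps of length one. Let $k_I\asymp N^{2c}$ be the number of points $t\mu_k$ in $I$, so that $\sum_Ik_I\ge(1-2\delta-o(1))N$. Let $N_I$ be the number of eigenvalues of $Y^\circ$ whose log modulus lies in $I$.

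Apply the last sentence of Theorem~\ref{thm:main} at both ends of $I$, with $c/4$ in place of $c$. It shows that $N_I=k_I+O(N^c)$ with probability $1-o(1)$, uniformly in $I$.

For each $I$, use the coupling of Theorem~\ref{thm:main} at an index $k$ with $t\mu_k\in I$, and let $\mathcal E_I$ be the event that it succeeds. Then
\begin{equation}
\sum_I\E[N_I;\mathcal E_I]\ge(1-2\delta-o(1))N .
\label{counted}
\end{equation}
On $\mathcal E_I$, the eigenvalues counted by $N_I$ have partners in the spectrum of $Y$ of the same type, real or non-real. Their log moduli lie within $o(1)$ of $I-\kappa kt/2N^2$. The shifts of neighbouring intervals differ by $O(\Lambda/N)$, so these ranges are disjoint.

Since $Y^\circ$ has $N$ eigenvalues in total, \eqref{counted} omits at most $(2\delta+o(1))N$ of them in expectation. Hence $\E\mathcal N(Y)\ge\E\mathcal N(Y^\circ)-(2\delta+o(1))N$. The same inequality holds for the numbers of non-real eigenvalues. Let $\delta\to0$.
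\end{proof}

\section{Conclusions and outlook}
\label{sec:conclusion}

We have shown that the bulk eigenvalues of a product of about $N$ matrices with i.i.d.\ entries agree locally with those of a Ginibre product, up to the dilation in~\eqref{rho}. The range of $t$ contains the whole critical regime and reaches polynomially far into both neighbouring regimes. For real matrices the agreement includes the distinction between real and non-real eigenvalues.

Several questions remain. The constant $c_0$ given by the proof is very small, and we expect Ginibre statistics to be universal for all $t=o(N)$. We have not treated the spectral edges or quaternionic entries. Corollary~\ref{cor:real} concerns the mean number of real eigenvalues, and its fluctuations would require a joint comparison at distant radii. Finally, Proposition~\ref{prop:last} makes no assumption on the matrix that multiplies $X_t$. It may therefore be useful for passing from singular values to eigenvalues in other products.

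\appendix

\section{Resolvent estimates}
\label{sec:appendix}

The estimates in this appendix use standard methods. We include the proofs because uniformity in the isometries is essential.

\begin{lemma}
\label{lem:local}
Let $X$ have independent entries with the same first two moments as $\xi/\sqrt N$, and let the $\sqrt NX_{ij}$ be uniformly subgaussian. Let $A=V^*XU$ with deterministic $N\times n$ isometries $U,V$. For fixed $\epsilon>0$ and $N^{-1+\epsilon}\le\eta\le10$,
\[
G(A;\eta)=i\nu(\eta)I+O_\prec\big((N\eta)^{-1/2}\big),\qquad\nu(\eta)=\frac2{\eta+\sqrt{\eta^2+4\alpha}}.
\]
By~\eqref{monotone}, it follows that $G(A;\eta)=O_\prec(1+1/N\eta)$ for all $0<\eta\le10$.
\end{lemma}

\begin{proof}
We use the following case of a theorem of He, Knowles and Rosenthal~\cite[Theorem 1.5]{HKR:2018}. Let $\mathsf H$ be Hermitian of size $2N$, with independent centred upper triangular entries, and suppose that all moments of $\sqrt N\mathsf H_{ij}$ are bounded. Let $\mathsf A$ be any deterministic Hermitian matrix, and put
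\[
\mathsf G=(\mathsf H+\mathsf A-i\eta)^{-1},\qquad\mathcal S(Z)=\E[\mathsf HZ\mathsf H],\qquad\Pi(Z)=I+(i\eta+\mathcal S(Z)-\mathsf A)Z .
\]
The equation $\Pi(\mathsf M)=0$ has a unique solution with $\im\mathsf M\ge0$. If $\norm{\mathsf M}\le C$ and $\mathsf G=O_\prec(\phi)$ with $1\le\phi\le N^{\epsilon/20}$, then $\Pi(\mathsf G)=O_\prec(\phi^4(N\eta)^{-1/2})$.

Complete $U,V$ to unitary matrices by $U_\perp,V_\perp$. Let $\mathsf H$ and $\mathsf A$ have zero diagonal blocks, and upper right blocks $X$ and $N^{10}V_\perp U_\perp^*$. Then $\mathcal S(Z)$ has diagonal blocks $N^{-1}\tr Z_{22}$ and $N^{-1}\tr Z_{11}$. Its off-diagonal blocks are $Z_{21}^T/N$ and $Z_{12}^T/N$ for $\beta=1$, and zero for $\beta=2$.

We first check that $\mathsf M$ is bounded. Uniqueness gives $\mathsf M=-\mathsf J\mathsf M^*\mathsf J$ with $\mathsf J=I\oplus(-I)$. Hence $\mathsf M$ has the form~\eqref{M}, with $A_1$ replaced by $A'=N^{10}V_\perp U_\perp^*+O(1/N\eta)$. The parameters satisfy $\omega_s=\eta+\omega_s\vartheta$, where $\vartheta=N^{-1}\tr(A'A'^*+\omega_1\omega_2)^{-1}$. So $\omega_1=\omega_2$ and $\vartheta<1$. Since $A'$ has $n$ singular values that are $o(1)$, we get $\omega_1^2\ge\alpha-o(1)$ and $\norm{\mathsf M}\le C$.

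By the Schur complement formula, overwhelmingly $\mathsf G=(V\oplus U)G(A;\eta)(V\oplus U)^*+O(N^{-5})$. Also $(V\oplus U)^*\mathsf A=0$. The transposed blocks contribute $O_\prec(\phi/N\eta)$ to $\Pi(\mathsf G)$, by the Ward identity. With $h=h_1=h_2>0$, the bound $G=O_\prec(\phi)$ therefore implies
\[
I+i(\eta+h)G=O_\prec\big(\phi^4(N\eta)^{-1/2}\big).
\]
Averaging the diagonal entries gives $(\eta+h)h=\alpha$ with the same error. If that error is at most $N^{-\epsilon/3}$, then $h=\alpha\nu$ and $G=i\nu I$, again with the same error. Start from the trivial bound for $\eta\ge1$, and decrease $\eta$ by factors $N^{\epsilon/100}$ using~\eqref{monotone}. This gives $G=O_\prec(1)$ throughout. The choice $\phi=1$ then gives the lemma.
\end{proof}

\begin{lemma}
\label{lem:gauss}
Let $A_1$ be deterministic, with $\norm{A_1}\le C$ and both dimensions at most $N$. Let $A_2=A_1+\sqrt{\tau/N}\,g$ with $\tau\le1$, and let $1/N\le\eta\le1$. Define $G$, $h_s$, $\omega_s$ and $M$ as in~\eqref{M}. If $G=O_\prec(\phi)$ with $1\le\phi\le N$, then $M^{-1}G=I+O_\prec(\phi^4(N\eta)^{-1/2})$.
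\end{lemma}

\begin{proof}
Let $\mathsf W$ be the Hermitian matrix with zero diagonal blocks and upper right block $\sqrt{\tau/N}\,g$. Take unit vectors $u,v$, with $u$ supported in one block, and put
\[
Z=u^*(M^{-1}G-I)v=-u^*\big(\mathsf W+i\tau\diag(h_2,h_1)\big)Gv .
\]
In $\E\abs Z^{2p}$, use the second expression for one factor $Z$, and apply Gaussian integration by parts to $\sum_{i,j}\bar u_i\mathsf W_{ij}G_{jv}$. When the derivative hits $G_{jv}$, the term containing $G_{jj}$ cancels the term with $h_s$. For $\beta=1$ there is a further term $\tau N^{-1}\sum_{i,j}\bar u_iG_{ji}G_{jv}\prec\phi/N\eta$.

To differentiate the other factors we use the first expression for $Z$. Up to conjugation and interchange of $i$ and $j$, the derivative is a sum of terms $G_{u'i}G_{jv'}$ and $N^{-1}(GEG)_{ij}$. Here $u',v'$ are bounded deterministic vectors and $E$ is a block projection. The coefficients are $O_\prec(\phi)$ and do not depend on $i,j$. Multiply by $\tau N^{-1}\bar u_iG_{jv}$ and sum over $i$. Then sum over $j$ using the Cauchy--Schwarz inequality and the Ward identity. The result is $O_\prec(\phi^3/N\eta)$. Thus, for every $\epsilon>0$ and up to a tiny error,
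\[
\E\abs Z^{2p}\le\frac{N^\epsilon\phi}{N\eta}\,\E\abs Z^{2p-1}+\frac{N^\epsilon\phi^3}{N\eta}\,\E\abs Z^{2p-2}.
\]
The inequalities of Young and Markov complete the proof.
\end{proof}

\begin{lemma}
\label{lem:tall}
Let $X$ have i.i.d.\ entries as in section~\ref{sec:results}, let $V$ be a deterministic $N\times n$ isometry, and define $T$ by~\eqref{T}. Then $\norm T\le C$ overwhelmingly. Up to errors $O_\prec(N^{-1/2})$,
\[
T=\frac{VV^*}{1-\alpha},\qquad T^2=\frac{VV^*}{(1-\alpha)^3},\qquad XT=0,\qquad (XTX^*)_{ii}=\alpha .
\]
The estimates are uniform over entry laws with bounded subgaussian norm.
\end{lemma}

\begin{proof}
For the norm we use the decomposition of the sphere from~\cite{RV:2008}. Overwhelmingly $\norm X\le C$. The Paley--Zygmund inequality and independence of the rows give $\Prob(\abs{Xu}\le c_1)\le e^{-c_1N}$ for each unit vector $u$. A union bound over a net then gives $\abs{Xu}\ge c_1/2$ for all unit vectors within $c_2$ of a $c_2N$-sparse vector, if $c_2>0$ is small enough.

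Any other unit vector has a part of norm at least $c_2$ whose coordinates are at most $(c_2N)^{-1/2}$. The central limit theorem in $\F$ gives $\Prob(\sqrt N\abs{(Xu)_i}\le y)\le Cy^\beta+o(1)$, uniformly. For fixed $y$ and large $N$, an exponential Markov inequality gives $\Prob(\abs{Xu}\le y)\le(Cy)^{\beta N}$. The vectors of this kind in the range of $V$ have a $(y/2C)$-net of size $(C/y)^{\beta n}$. Since $n\le(1-\delta/2)N$, the union bound succeeds for a sufficiently small constant $y$. Thus $\norm T\le C$ overwhelmingly.

Let $x_i^*$ be the $i$-th row of $X$, and let $T^{(i)}$ be defined with this row set to zero. The same argument bounds $\norm{T^{(i)}}$. With $q_i=x_i^*T^{(i)}x_i$,
\begin{equation}
T=T^{(i)}-\frac{T^{(i)}x_ix_i^*T^{(i)}}{1+q_i},\qquad Tx_i=\frac{T^{(i)}x_i}{1+q_i}.
\label{rankone}
\end{equation}
The Hanson--Wright inequality gives $q_i=N^{-1}\tr T+O_\prec(N^{-1/2})$. The numbers $(XTX^*)_{ii}=q_i/(1+q_i)$ sum to $n+O(N^{-9})$. This proves the last estimate, and shows that $(1+q_i)^{-1}=1-\alpha+O_\prec(N^{-1/2})$.

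By~\eqref{rankone}, setting row $i$ to zero changes each of $u^*Tv$, $u^*T^2v$ and $u^*XTv$ by $O_\prec(N^{-1}+\abs{u_i}N^{-1/2})$. Burkholder's inequality shows that each of them is within $O_\prec(N^{-1/2})$ of its mean. To find the means, insert~\eqref{rankone} into
\[
VV^*=\sum_iTx_ix_i^*VV^*+O(N^{-10}),\qquad T=\sum_iTx_ix_i^*T+O(N^{-10}).
\]
Up to errors $O_\prec(N^{-1/2})$ this gives $VV^*=(1-\alpha)\E T$ and $\E T=(1-\alpha)^2\E T^2$. Finally, $x_i^*T^{(i)}v$ is centred, so $\E x_i^*Tv\prec N^{-1}$. Hence $\E u^*XTv\prec N^{-1/2}$.
\end{proof}

\end{document}
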